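\documentclass[11pt]{llncs}

\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{algorithmic}
\usepackage{algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\RET}{\STATE \textbf{return~}}
\newcommand{\sh}{\mathit{shadow}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Faster Algorithms for Batched Dominance \\
and Applications to Maxima in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The maxima of $n$ points in $\mathbb{R}^d$ have been computable in
$O(n\log^{d-2}n)$ time since 1975. Later work lowered the bound to
$O(n\log^{d-3}n)$, but each additional dimension has continued to cost a full
logarithmic factor. We show that it need only cost half of one. For all
constants $d\ge4$ and $\eps>0$ we compute the maxima deterministically in
$O(n\log^{d/2-1+\eps}n)$ time, which is an improvement in every dimension
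$d\ge5$. The same bound holds for a batch of $n$ {\em dominance queries}. The
algorithm has a step resembling the simultaneous descent used to intersect ranges in wavelet
trees. We apply it to {\em nearest neighbors} under the $L_1$ metric, to
{\em dominance reporting}, and to {\em box containment}.
\end{abstract}

\section{Introduction}

A point $p\in\mathbb{R}^d$ {\em dominates} a point $q$, written $p\succ q$, if
$p_i>q_i$ for every coordinate $i$. Given a set $P$ of {\em red} points and a
set $Q$ of {\em blue} points, with $n$ points in total, three basic problems of
computational geometry are
\begin{eqnarray*}
\mathit{maxima}(P) &~=~& \textrm{the points of $P$ dominated by no point of $P$,}\\
\mathit{dom\_search}(P,Q) &~=~& \textrm{for each $q\in Q$, some $p\in P$ with
$p\succ q$, if there is one,}\\
\mathit{dom\_report}(P,Q) &~=~& \textrm{all pairs $(p,q)\in P\times Q$ with $p\succ q$.}
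\end{eqnarray*}
The maxima are known as the Pareto front in optimization and as the skyline in
databases \cite{BKS01}.

Kung, Luccio and Preparata \cite{KLP75} found the maxima in
$O(n\log^{d-2}n)$ time.\footnote{All logarithms are binary. The dimension $d$
and the parameter $\eps$ are fixed, and hidden constants depend on them.}
The best published bound for $d\ge4$ is $O(n\log^{d-3}n)$ \cite{CLP11,ACT14}.
The progress has come from faster solutions in three and four dimensions, while
the remaining dimensions are still removed one at a time, each at a logarithmic
cost. This leaves the question of whether the exponent must be $d-O(1)$.

In this paper we answer that question negatively. We solve $\mathit{maxima}$
and $\mathit{dom\_search}$ in deterministic worst-case time
\[ O\left(n\log^{d/2-1+\eps}n\right). \]
Apart from the $\eps$, the exponent falls from $2$ to $3/2$ in five dimensions,
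from $3$ to $2$ in six, and from $7$ to $4$ in ten. The input coordinates are
only compared, and no word packing is used. For even $d$, the exponent $d/2-1$
is the one that divide and conquer achieves on a very special case, that of
testing points against boxes in $d/2$ dimensions.

We borrow the general idea of pruning from the range intersection algorithm of Gagie, Navarro and
Puglisi \cite{GNP12}. It takes two sets down a trie together and abandons a
branch as soon as a local test shows that the branch has no answer. Its
analysis bounds the number of places where the descent can stop. We take a red
set and a blue set down a product of $d$ tries in a similar manner. Here the
descent must also choose which coordinate to advance, and we choose one along
which neither set is internally ordered. This makes the stopping places scarce.
Any two points that differ in every coordinate split the coordinates into
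two sides, according to which point is larger. We prove that a stopping place is
essentially determined by its depths on {\em either} side of such a split, so
it suffices to count on the cheaper side.

As applications, we find all bichromatic $L_1$ nearest neighbors in
$O(n\log^{(d+1)/2+\eps}n)$ time, and we solve $\mathit{dom\_report}$ at an
additional cost of $O(\log^\eps n)$ per pair. The latter result roughly halves
the exponent for listing the containments among a set of boxes.

Section~\ref{sec:tries} recalls the wavelet tree descent and proves some
auxiliary lemmas. Section~\ref{sec:dom} reviews earlier work on dominance and
defines the instances on which we recurse. Section~\ref{sec:alg} contains the
new algorithm, and Sections~\ref{sec:max} and~\ref{sec:rep} its applications.
Section~\ref{sec:concl} discusses what remains open.

\section{Wavelet Trees and Tries}
\label{sec:tries}

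A wavelet tree \cite{GGV03} distributes a sequence over the binary trie of its
alphabet, so that each node represents the elements having a given prefix. To
intersect two ranges of the sequence, Gagie et al.~\cite{GNP12} map both ranges
from a node to its children and enter only the children where both are
nonempty. They bound the number of stopping places by the alternation of the
instance \cite{BK02}, which can be far smaller than the trie. Our descent resembles this
pattern of computation, but does not need the succinct representation.

We work on grids in which coordinate $i$ is an integer of $w_i\ge1$ bits. We
call $w_i$ its {\em width} and put $w=\max_i w_i$. A {\em box} is a product of
$d$ integer intervals. Strings of $O(w)$ bits can be sorted, grouped or looked
up in $O(w)$ time each by means of a binary trie.

The three lemmas of this section are standard. The first uses tries of constant
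height, as in Bentley and Maurer's range searching structures \cite{BM80}.

\begin{lemma}\label{lem:bricks}
Let $\Gamma=2^\mu$, where $\mu=w/c$ for a constant $c\ge1$, and let $w$ be
sufficiently large. There is a family of boxes, called {\em bricks}, such that
each grid point lies in $O(1)$ bricks, and each box is a disjoint union of at
most $\Gamma/w$ bricks. Given $N$ points and $m$ boxes, in $O(Nw+m\Gamma)$ time
we can find a box containing each point and a point inside each box, whenever
these exist.
\end{lemma}
\begin{proof}
Cut each coordinate into at most $h=O(1)$ chunks of at most $\mu/(2d)$ bits.
Call an interval aligned if it consists of all the values that start with given
chunks, and let the bricks be the products of aligned intervals. A point lies
in at most $(h+1)^d$ bricks. An interval is the disjoint union of its maximal
aligned subintervals, of which there are at most $2h\,2^{\mu/(2d)}$. Hence a box
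splits into at most $(2h)^d2^{\mu/2}\le\Gamma/w$ bricks. For the last claim,
list the bricks containing each point and the bricks forming each box, and
group equal bricks in $O(w)$ time per item.
\qed
\end{proof}

\begin{lemma}\label{lem:mono}
Among more than $m^{2^{d-1}}$ vectors of dimension at most $d$, any two of which
differ in every coordinate, some $m+1$ can be arranged in a sequence that is
strictly monotone in every coordinate.
\end{lemma}
\begin{proof}
By the Erd\H{o}s--Szekeres theorem \cite{ES35}, a sequence of more than $t^2$
distinct numbers has a monotone subsequence of length more than $t$. Sort by the
first coordinate and apply this to each of the others in turn.
\qed
\end{proof}

\begin{lemma}\label{lem:anti}
Let $1\le t\le d$ and $X\subseteq\prod_{i=1}^t\{1,\ldots,k_i\}$. If no element
of $X$ dominates another, then $|X|\le d\,(\prod_i k_i)/\min_i k_i$.
\end{lemma}
\begin{proof}
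Move each element in direction $(-1,\ldots,-1)$ until some coordinate equals
$1$. This map is injective on $X$, and its image has at most
$\sum_a\prod_{i\ne a}k_i$ elements.
\qed
\end{proof}

\section{Dominance Concepts}
\label{sec:dom}

\subsection{Earlier Algorithms}
\label{sec:prev}

Comparing all pairs solves the three problems in quadratic time. The classical
alternative is multidimensional divide and conquer \cite{KLP75,Ben80}, which
splits at the median of one coordinate, recurses on both halves, and solves an
instance with one dimension fewer across the split. Gabow, Bentley and Tarjan
\cite{GBT84} improved the bound for maxima to $O(n\log^{d-3}n\log\log n)$ for
$d\ge4$. Chan, Larsen and P\u{a}tra\c{s}cu \cite{CLP11} obtained expected time
$O(n\log^{d-3}n)$ on the word RAM, and $O(n\log^{d-3}n+k)$ for reporting $k$
pairs. Afshani, Chan and Tsakalidis \cite{ACT14} removed the randomization.
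There are also algorithms sensitive to the number of maxima \cite{KS85}, and
instance-optimal ones for $d\le3$ \cite{ABC17}. These do not improve the worst
case.

A familiar transformation, also used for query lower bounds \cite{AAL12}, puts
these exponents in context. A box $\prod_{i=1}^m[a_i,b_i]$ contains a point $x$
in its interior exactly when
\[ (b_1,-a_1,\ldots,b_m,-a_m)\succ(x_1,-x_1,\ldots,x_m,-x_m). \]
Thus dominance in $d=2m$ dimensions includes batched point-in-box testing in $m$
dimensions. For that problem, divide and conquer takes $O(n\log^{m-1}n)$ time
when $m\ge2$, and word packing gives $O(n\log^{m-2+1/m}n)$ \cite{CP10}. A
coefficient of $d$ below our $1/2$ would therefore also bring the coefficient
of $m$ below $1$ for batched orthogonal range searching of this kind.

\subsection{Instances, Levels and Windows}
\label{sec:inst}

Fix $d\ge4$ and $0<\eps\le1$, and let $\eta=\eps/d$. Put $R_0=1$. For
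$j=0,\ldots,d-1$ choose powers of two, first $K_j$ and then $R_{j+1}$, so large
that
\begin{eqnarray}
d\,10^d\,(1+\log K_j)^d\,R_j\,K_j^{-\eta} &~\le~& 1/4, \label{eq:K}\\
(d+1)\,K_j^d\,\left(2^{d+1}R_j/R_{j+1}\right)^{\eta} &~\le~& 1/4. \label{eq:R}
\end{eqnarray}
All these numbers are constants, and (\ref{eq:R}) implies
$R_{j+1}\ge2^{d+1}R_jK_j$.

An {\em instance} consists of $N$ red and blue grid points, possibly with
repetitions. Its widths must be powers of two satisfying $w/w_i\le R_d$. A
{\em dominating pair} is a pair $(p,q)$ with $p$ red, $q$ blue and $p\succ q$.
We then call $p$ a {\em witness} for $q$. The {\em potential} of the instance is
\[
\Phi~=~\Bigl(\prod_i w_i\Bigr)^{\eta}\,
\min_{a\ne b}\Bigl(\prod_{i\notin\{a,b\}}w_i\Bigr)^{1/2}
~=~\frac{(\prod_i w_i)^{1/2+\eta}}{(\max_{a\ne b}w_aw_b)^{1/2}}.
\]
Since the widths are within a constant factor of each other,
$\Phi=\Theta(w^{d/2-1+\eps})=\Omega(w)$. The first expression shows that
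dividing one width by $t\ge1$ divides $\Phi$ by at least $t^\eta$.

If $w$ is bounded by a constant, the grid has constant size, and we solve the
instance in $O(N)$ time by grouping equal points. From now on we assume that $w$
exceeds a sufficiently large constant.

At most $d-1$ of the ratios $w/w_i$ exceed $1$, so one of the $d$ intervals
$(R_j,R_{j+1}]$ contains none of them. For such a $j$ write
\[ R=R_j,\qquad K=K_j,\qquad \mu=w/R_{j+1},\qquad \Gamma=2^\mu. \]
Each coordinate is either {\em long}, with $w_i\ge w/R$, or {\em short}, with
$w_i<\mu$. Let $\Lambda\ne\emptyset$ be the set of long coordinates. Note that
\begin{equation}\label{eq:mu}
2^{d+1}\mu~\le~w_i/K\qquad\textrm{for all }i\in\Lambda.
\end{equation}

We read each long coordinate as a string of $K$ {\em digits} of $w_i/K$ bits,
most significant first. A {\em level} is a vector
$\ell\in\{0,\ldots,K\}^\Lambda$. The {\em prefix} $x^\ell$ of a point $x$ is the
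vector whose component $x^\ell_i$, for $i\in\Lambda$, is the number formed by
the first $\ell_i$ digits of $x_i$ (zero if $\ell_i=0$). Vectors are compared
componentwise, and $\one_I$ is the indicator vector of $I\subseteq\Lambda$. A
{\em node} of level $\ell$ consists of the grid points with a given prefix
$x^\ell$. Fixing the short coordinates as well divides a node into at most
$2^{d\mu}$ {\em cells}.

The {\em split level} of a dominating pair $(p,q)$ is the vector
$\sigma\in\{0,\ldots,K-1\}^\Lambda$ in which $\sigma_i$ is the number of leading
digits shared by $p_i$ and $q_i$. Thus $p^\ell_i=q^\ell_i$ if
$\ell_i\le\sigma_i$, and $p^\ell_i>q^\ell_i$ otherwise.

A {\em window} is a set of levels
$D=\prod_{i\in\Lambda}D_i\subseteq\{0,\ldots,K-1\}^\Lambda$ in which each
$D_i=\{a_i,\ldots,a_i+r_i-1\}$ is dyadic, meaning that $r_i$ is a power of two
dividing $a_i$. We call $r$ its {\em shape} and $a$ its {\em base}. To
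{\em restrict} to $D$ some points lying in one node of level $a$, we keep only
digits $a_i+1,\ldots,a_i+r_i$ of each long coordinate and leave the short
coordinates unchanged. This divides each long width $w_i$ by $K/r_i$. The next
lemma is immediate from the definitions.

\begin{lemma}\label{lem:window}
A red point $p$ and a blue point $q$ form a dominating pair with split level in
$D$ if and only if they lie in the same node at the base of $D$ and form a
dominating pair after restriction to $D$.
\end{lemma}

Recursing on blocks of digits is an old device in integer sorting \cite{KR84}
and in orthogonal searching \cite{CNRT18}. Used directly, it would send each
point to all the windows of shape $(1,\ldots,1)$. With $d$ long coordinates this
makes $K^d$ copies in order to divide the widths by $K$, and leads to the
exponent $d$. We will send each point to far fewer windows.

\section{The New Algorithm}
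\label{sec:alg}

\begin{theorem}\label{thm:main}
For all constants $d\ge4$ and $\eps>0$, problem $\mathit{dom\_search}$ on $n$
points in $\mathbb{R}^d$ can be solved deterministically in
$O(n\log^{d/2-1+\eps}n)$ time.
\end{theorem}

We will reduce an instance, in $O(Nw)$ time, to smaller instances called its
{\em children}. For each point, the potentials of the children that receive it
will add up to at most $\Phi/2$.

\subsection{Sentinels}
\label{sec:sent}

The descent needs a test for abandoning a branch. We obtain one from a small
hitting set for the populous boxes, in the spirit of an $\eps$-net \cite{HW87},
whose members are known to take part in no domination. They are auxiliary grid
points and do not belong to the instance.

\begin{lemma}\label{lem:sent}
In $O(Nw)$ time we can delete some blue points, giving a witness for each, and
compute $O(N/\Gamma)$ red and blue {\em sentinels} such that, in the remaining
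instance:
\begin{enumerate}
\item[(i)] every box with at least $\Gamma^2$ points of one color contains a
sentinel of that color;
\item[(ii)] no red sentinel dominates a blue point or a blue sentinel, and no
red point dominates a blue sentinel.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a brick heavy for a color if it initially holds at least $\Gamma$ points of
that color. There are $O(N/\Gamma)$ heavy bricks. The red sentinels are the lower
corners of the bricks heavy for red. If such a corner dominates a blue point,
then any red point of the brick is a witness for it, and we delete the blue
point.

Next consider each brick heavy for blue. If some red point dominates its upper
corner, then that point is a witness for all the blue points in the brick, and
we delete them. Otherwise its upper corner becomes a blue sentinel. Both steps
test $N$ points against $O(N/\Gamma)$ boxes, so they take $O(Nw)$ time by
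Lemma~\ref{lem:bricks}.

A box with $\Gamma^2$ remaining points of one color contains a brick with at
least $\Gamma$ of them. That brick is heavy and was not emptied, so it supplied
a sentinel. This proves (i). The only case of (ii) not enforced directly is that
of two sentinels. If a red sentinel dominated a blue sentinel, then so would the
red points of its brick, which is impossible.
\qed
\end{proof}

We work with the remaining instance from here on. For a level $\ell$ and a set
$I\subseteq\Lambda$, the {\em shadow} of a blue point $x$ is the box
\[
\sh(x,\ell,I)=\{\,s:~s^\ell\le x^\ell,~~s^\ell_i<x^\ell_i\textrm{ for }i\in I,
~~s_i=x_i\textrm{ for }i\notin\Lambda\,\}.
\]
The shadow of a red point is defined with both inequalities reversed. The
{\em signature} of $x$ is the set of pairs $(\ell,I)$ for which $\sh(x,\ell,I)$
contains a sentinel of the color of $x$. Points with the same color and the same
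signature form a {\em class}. Since $K$ is a constant, there are $O(1)$ classes.

For fixed $(\ell,I)$, the points whose shadow contains a given sentinel form a
box. Hence $O(1)$ applications of Lemma~\ref{lem:bricks} compute all the
signatures in $O(Nw)$ time.

\subsection{Rich and Poor Levels}
\label{sec:rich}

Let $Y$ be a class and let $\sigma\in\{0,\ldots,K-1\}^\Lambda$. By the
{\em next digit} of a point in coordinate $i\in\Lambda$ we mean digit
$\sigma_i+1$. In each cell of level $\sigma$ we scan the points of $Y$, and
select a point if its next digit differs, in every long coordinate, from those
of all the points already selected in that cell. We say that $\sigma$ is
{\em rich} for $Y$ if more than $\Gamma^{2^d}$ points are selected in some cell,
and {\em poor} for $Y$ otherwise.

Every point shares its next digit with a selected point of its cell (possibly
itself) in some long coordinate. We record one such coordinate as the
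{\em label} of the point at $\sigma$. All the scans together take $O(Nw)$ time.

At a poor level, the points with a given label have few distinct next digits in
that coordinate, and this will make them cheap to handle. A rich level supplies
a partition of the long coordinates into two sides.

\begin{lemma}\label{lem:rich}
Let $\sigma$ be rich for $Y$. There are a partition $\Lambda=A\cup B$ and points
$y,y'\in Y$ in a common cell of level $\sigma$ such that:
\begin{enumerate}
\item[(i)] the next digit of $y$ is larger than that of $y'$ in every coordinate
of $A$, and smaller in every coordinate of $B$;
\item[(ii)] the signature of $Y$ contains $(\sigma+\one_A,A)$ and
$(\sigma+\one_B,B)$;
\item[(iii)] the signature of $Y$ contains $(\ell,\emptyset)$ for every
$\ell\le\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:mono}, some cell contains a sequence of $\Gamma^2+1$ points of
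$Y$ whose next digits are strictly monotone in every long coordinate. Let $y$ be
the first and $y'$ the last, and let $A$ and $B$ be the sets of decreasing and
increasing coordinates, respectively. This gives (i).

Suppose $Y$ is blue. The $\Gamma^2$ points of the sequence other than $y$ lie in
$\sh(y,\sigma+\one_A,A)$, and those other than $y'$ lie in
$\sh(y',\sigma+\one_B,B)$. Both shadows contain sentinels by
Lemma~\ref{lem:sent}(i). If $Y$ is red, the same holds with $y$ and $y'$
exchanged. This gives (ii). For $\ell\le\sigma$ the whole sequence lies in
$\sh(y,\ell,\emptyset)$, which gives (iii).
\qed
\end{proof}

\subsection{Simultaneous Descent}
\label{sec:desc}

Call $\sigma$ {\em admissible} for $Y$ if it is rich for $Y$ and the signature
of $Y$ contains no pair $(\ell,I)$ such that $\ell_i>\sigma_i$ for all
$i\in\Lambda\setminus I$. Whenever the signature of $Y$ contains
$(\ell,\emptyset)$, fix an inclusion-maximal set $J(Y,\ell)$ among the sets $I$
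for which it contains $(\ell,I)$. By Lemma~\ref{lem:rich}(iii), $J(Y,\ell)$ is
defined for all $\ell\le\sigma$ when $\sigma$ is admissible.

For every red class $Y^+$, blue class $Y^-$ and level $\sigma$ admissible for
both, we run Algorithm~\ref{alg:desc}. It takes the two classes down from the
root, one digit at a time, along coordinates that belong to neither of their
sets $J$. It stops as soon as one coordinate reaches its depth in $\sigma$.

\begin{algorithm}[t]
\caption{Simultaneous descent of a red class $Y^+$ and a blue class $Y^-$
towards a level $\sigma$ admissible for both. It returns a window containing
$\sigma$, or $\perp$ if the descent is abandoned.}
\label{alg:desc}
$\mathbf{descend}(Y^+,Y^-,\sigma)$
\begin{algorithmic}
\STATE $\rho\leftarrow(0,\ldots,0)$
\WHILE{$\rho_i<\sigma_i$ for all $i\in\Lambda$}
  \STATE $F\leftarrow\Lambda\setminus(J(Y^+,\rho)\cup J(Y^-,\rho))$
  \IF{$F=\emptyset$}
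     \RET $\perp$
  \ENDIF
  \STATE $i\leftarrow\min F$, ~$\rho_i\leftarrow\rho_i+1$
\ENDWHILE
\FOR{$i\in\Lambda$}
  \STATE $r_i\leftarrow$ the largest power of two not exceeding $\sigma_i-\rho_i+1$
\ENDFOR
\RET the window of shape $r$ that contains $\sigma$
\end{algorithmic}
\end{algorithm}

When the descent succeeds, we call the final value of $\rho$ its {\em stopping
level}. It satisfies
\begin{equation}\label{eq:shape}
r_i-1~\le~\sigma_i-\rho_i~\le~2r_i-2\qquad\textrm{for all }i\in\Lambda,
\end{equation}
and $r_i=1$ for at least one $i$. Let $W(Y)$ be the set of windows returned by
the descents in which class $Y$ takes part. There are $O(1)$ descents of $O(1)$
steps each.

The next lemma shows that no dominating pair is lost at a rich level.

\begin{lemma}\label{lem:complete}
Let $(p,q)$ be a dominating pair with $p\in Y^+$ and $q\in Y^-$, whose split
level $\sigma$ is rich for both classes. Then $\sigma$ lies in a window of
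$W(Y^+)\cap W(Y^-)$.
\end{lemma}
\begin{proof}
Suppose $\sigma$ is not admissible for $Y^-$. Then a blue sentinel $s$ lies in
some $\sh(q,\ell,I)$ with $\ell_i>\sigma_i$ for all $i\in\Lambda\setminus I$.
For $i\in I$ we have $s_i<q_i<p_i$. For $i\in\Lambda\setminus I$ we have
$s^\ell_i\le q^\ell_i<p^\ell_i$. For short $i$ we have $s_i=q_i<p_i$. Hence
$p\succ s$, contrary to Lemma~\ref{lem:sent}(ii). Symmetrically, if $\sigma$ were
not admissible for $Y^+$, a red sentinel would dominate $q$. So the descent is
run on $(Y^+,Y^-,\sigma)$.

Suppose it is abandoned at a level $\ell\le\sigma$. Take a red sentinel
$t\in\sh(p,\ell,J(Y^+,\ell))$ and a blue sentinel $s\in\sh(q,\ell,J(Y^-,\ell))$.
Then
\[ t^\ell~\ge~p^\ell~=~q^\ell~\ge~s^\ell. \]
The two sets $J$ cover $\Lambda$, so in each long coordinate at least one of the
inequalities is strict. In each short coordinate $t_i=p_i>q_i=s_i$. Hence
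$t\succ s$, again contrary to Lemma~\ref{lem:sent}(ii).
\qed
\end{proof}

The rule for choosing coordinates gives stopping levels the following property.
It refers to one class only, so it lets us compare descents that this class made
with different partners.

\begin{lemma}\label{lem:stop}
Let $\rho$ be the stopping level of a descent in which $Y$ takes part. Let
$y,y'\in Y$ have the same short coordinates and satisfy $y^\rho\le(y')^\rho$.
Then $y_i$ and $y'_i$ share at least $\rho_i-1$ leading digits, for every
$i\in\Lambda$.
\end{lemma}
\begin{proof}
Assume $\rho_i\ge1$, and let $\ell\le\rho$ be the level from which coordinate $i$
was last advanced. Then $\ell_i=\rho_i-1$ and $i\notin J$, where $J=J(Y,\ell)$.
Truncating the prefixes gives $y^\ell\le(y')^\ell$. Suppose this inequality is
strict in coordinate $i$. If $Y$ is blue, then
\[ \sh(y,\ell,J)~\subseteq~\sh(y',\ell,J\cup\{i\}), \]
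and if $Y$ is red, the same holds with $y$ and $y'$ exchanged. The smaller shadow
contains a sentinel of the color of $Y$, so the signature of $Y$ contains
$(\ell,J\cup\{i\})$. This contradicts the maximality of $J$.
\qed
\end{proof}

\subsection{Counting the Windows}
\label{sec:count}

We now show that a class uses only about the square root of the number of
windows of each shape. Let $\Phi_D$ denote the potential after restriction to a
window $D$.

\begin{lemma}\label{lem:count}
For every class $Y$ we have $\sum_{D\in W(Y)}\Phi_D\le\Phi/4$.
\end{lemma}
\begin{proof}
For each $D\in W(Y)$ fix a descent involving $Y$ that returned it. Let $\sigma$
be its target and $\rho$ its stopping level, and fix $A$, $B$, $y$ and $y'$ as
given by Lemma~\ref{lem:rich} for $Y$ and $\sigma$. Both $A$ and $B$ are
nonempty, as otherwise the signature would contain
$(\sigma+\one_\Lambda,\Lambda)$ and $\sigma$ would not be admissible.

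Group the windows by their shape $r$ and their partition $(A,B)$. There are at
most $2^d(1+\log K)^d$ groups. Fix a group $G$, let $k_i=K/r_i$ and
$\Pi=\prod_{i\in\Lambda}k_i$, and let $a$ and $b$ minimize $k_i$ over $A$ and over
$B$, respectively. Since some $r_i$ equals $1$, we have $\Pi\ge K$. Write $D_A$
for $(D_i)_{i\in A}$. Below, $D$ and $\tilde D$ are windows of $G$, and
$\tilde\sigma$ and $\tilde\rho$ are the levels fixed for $\tilde D$.

\smallskip
{\em At most $5^d$ windows of $G$ share the same $D_A$.}
Suppose $D_A=\tilde D_A$. For $i\in A$, both $\sigma_i$ and $\tilde\sigma_i$ lie
in one interval of $r_i$ integers, so (\ref{eq:shape}) gives
\[ \tilde\rho_i~\le~\tilde\sigma_i-(r_i-1)~\le~\sigma_i. \]
Thus the points $y,y'$ fixed for $D$ have equal prefixes at level $\tilde\rho$
in the coordinates of $A$. In the coordinates of $B$ we have $y_i<y'_i$.
Therefore $y^{\tilde\rho}\le(y')^{\tilde\rho}$. The two points lie in one cell,
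so Lemma~\ref{lem:stop} applies. As they share exactly $\sigma_i$ leading digits
in each long coordinate, we obtain $\tilde\rho_i-1\le\sigma_i$ for all
$i\in\Lambda$. By (\ref{eq:shape}) again,
\[ \tilde\sigma_i~\le~\tilde\rho_i+2r_i-2~<~\sigma_i+2r_i. \]
Exchanging the two windows gives $|\tilde\sigma_i-\sigma_i|<2r_i$. Hence, given
$D$, there are at most five choices for each $\tilde D_i$.

\smallskip
{\em There are at most $d\,(\prod_{i\in A}k_i)/k_a$ distinct values of $D_A$.}
Suppose $\tilde D_i$ lies entirely before $D_i$ for all $i\in A$. Then
$\sigma_i>\tilde\sigma_i$ for all $i\in A=\Lambda\setminus B$. But the signature
of $Y$ contains $(\sigma+\one_B,B)$, so $\tilde\sigma$ would not be admissible.
Thus, viewing the values $D_A$ as elements of $\prod_{i\in A}\{1,\ldots,k_i\}$,
none dominates another, and Lemma~\ref{lem:anti} applies.

\smallskip
Both claims also hold for $B$, by exchanging $A$ with $B$ and $y$ with $y'$. We
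get two bounds on $|G|$, and their geometric mean is
\[ |G|~\le~d\,5^d\left(\frac{\Pi}{k_ak_b}\right)^{1/2}. \]

Restriction to a window of $G$ divides the product of the widths by $\Pi$. The
largest product of two widths is at most $w^2$ before the restriction, and at
least $w_aw_b/(k_ak_b)\ge w^2/(R^2k_ak_b)$ after it. Consequently
\[
\frac{\Phi_D}{\Phi}~\le~\Pi^{-1/2-\eta}\,R\,(k_ak_b)^{1/2}
~\le~R\,K^{-\eta}\left(\frac{k_ak_b}{\Pi}\right)^{1/2}.
\]
So $G$ contributes at most $d\,5^dRK^{-\eta}\,\Phi$ to the sum. Adding over the
groups and using (\ref{eq:K}) gives the lemma.
\qed
\end{proof}

\subsection{The Recursion}
\label{sec:rec}

We create two kinds of children, omitting those without points.

A {\em rich child} is specified by a window $D$ and a node at its base. It
consists of the points in that node whose class $Y$ has $D\in W(Y)$, restricted
to $D$.

A {\em poor child} is specified by a level $\sigma\in\{0,\ldots,K-1\}^\Lambda$,
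a node of that level, a color, and a coordinate $i\in\Lambda$. Let $X$ be the
set of points of that color in the node whose label at $\sigma$ is $i$ and for
whose class $\sigma$ is poor. The child consists of $X$ and all the points of
the other color in the node, restricted to the window $\{\sigma\}$.

We shrink coordinate $i$ of a poor child further. The node has at most
$2^{d\mu}$ cells and there are $O(1)$ classes, so after the restriction the
points of $X$ take only $s=O(2^{d\mu}\Gamma^{2^d})$ values $v_1<\cdots<v_s$ in
that coordinate. Replace $v_t$ by $2t-1$, and replace any other value by twice
the number of values $v_t$ below it. This preserves every comparison between a
red and a blue point. Since $d+2^d<2^{d+1}$ and $w$ is large, the new values fit
in $2^{d+1}\mu$ bits, and we take this as the new width of coordinate $i$.

\begin{lemma}\label{lem:step}
The children are instances and can be built in $O(Nw)$ time. Moreover:
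\begin{enumerate}
\item[(i)] two remaining points form a dominating pair if and only if they do so
in some child;
\item[(ii)] for each point, the potentials of the children containing it add up
to at most $\Phi/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
All the new widths are powers of two. By (\ref{eq:mu}), no width increases, and
each width that changes remains at least $\mu\ge w/R_d$. So the children are
instances. Each point goes to $O(1)$ children, which are formed by grouping and
sorting strings of $O(w)$ bits.

By Lemma~\ref{lem:window}, a dominating pair of a child is one of the parent.
Conversely, take a dominating pair of remaining points, with split level
$\sigma$. If $\sigma$ is rich for the classes of both points, the pair appears in
a rich child by Lemmas~\ref{lem:complete} and~\ref{lem:window}. Otherwise
$\sigma$ is poor for the class of one of them. The pair then appears in the poor
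child given by $\sigma$, their common node, and the color and label of that
point. This proves (i).

A point of class $Y$ lies in one rich child for each $D\in W(Y)$, and these
contribute at most $\Phi/4$ by Lemma~\ref{lem:count}. For each of the at most
$K^d$ levels $\sigma$, it lies in at most $d+1$ poor children: one as a member of
$X$, and $d$ as a point of the other color. In each of these, some width falls
from at least $w/R_j$ to $2^{d+1}w/R_{j+1}$, so the potential is at most
$(2^{d+1}R_j/R_{j+1})^\eta\,\Phi$. By (\ref{eq:R}), the poor children contribute
at most $\Phi/4$ as well. This proves (ii).
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
To solve an instance, apply Lemma~\ref{lem:sent}, build the children, and solve
them recursively. Each remaining blue point keeps any witness it receives from a
child. This is correct by Lemma~\ref{lem:step}(i).

Define the weight of an instance as $N\Phi$. The work outside the recursive
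calls is $O(Nw)=O(N\Phi)$, also in the base case. By Lemma~\ref{lem:step}(ii),
the total weight of the children is at most half that of their parent. The total
time is therefore proportional to the weight of the first instance.

To form that instance, sort the input in each coordinate and replace the values
by their ranks, giving equal ranks to equal values. This takes $O(n\log n)$ time.
Take all the widths equal to the least power of two that is at least $\log n$.
The weight is then $O(n\log^{d/2-1+\eps}n)$.
\qed
\end{proof}

\section{Maxima and Nearest Neighbors}
\label{sec:max}

\begin{theorem}\label{thm:max}
For all constants $d\ge4$ and $\eps>0$, the maxima of $n$ points in
$\mathbb{R}^d$ can be computed deterministically in $O(n\log^{d/2-1+\eps}n)$
time.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} to a red and a blue copy of the set. The maxima are
the points whose blue copy receives no witness.
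\qed
\end{proof}

Ties can be treated in any of the usual ways. If $p$ should eliminate $q$
whenever $p\ge q$ and $p\ne q$, break ties in each coordinate by the
lexicographic order of the points when computing ranks. If the relation wanted
in $\mathit{dom\_search}$ is $p\ge q$, rank a blue value before an equal red one.

The connection between $L_1$ proximity and dominance is classical \cite{GBT84},
and it has so far given exponents of the form $d-O(1)$.

\begin{corollary}\label{cor:nn}
Let $d\ge3$, and consider $n$ red and blue points in $\mathbb{R}^d$, with weights
on the red ones. In $O(n\log^{(d+1)/2+\eps}n)$ time we can find, for every blue
point $q$, a red point $p\ge q$ of minimum weight, if there is one. In the same
time we can find a nearest red point to every blue point under the $L_1$ metric.
\end{corollary}
\begin{proof}
Append the negated weight to each red point and a negated threshold to each blue
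point. One call to Theorem~\ref{thm:main} in dimension $d+1$ tells each blue
point $q$ whether some red $p\ge q$ has weight at most its threshold. With
$O(\log n)$ calls, all the blue points carry out their binary searches over the
sorted weights.

For $p\ge q$ the $L_1$ distance is $\sum_ip_i-\sum_iq_i$, so the weights
$\sum_ip_i$ yield the nearest such $p$. Repeat this for the $2^d$ reflections of
the axes and keep the best answer.
\qed
\end{proof}

\section{Dominance Reporting and Box Containment}
\label{sec:rep}

To list all the dominating pairs, we must report all the pairs of a point before
deleting it. We must also limit the number of times that a pair is found.

\begin{theorem}\label{thm:rep}
For all constants $d\ge4$ and $\eps>0$, problem $\mathit{dom\_report}$ can be
solved deterministically in $O(n\log^{d/2-1+\eps}n+k\log^\eps n)$ time, where
$k$ is the number of pairs reported.
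\end{theorem}
\begin{proof}
Consider an instance with $k'$ dominating pairs. We modify the proof of
Lemma~\ref{lem:sent} as follows. Mark each blue point dominated by the lower
corner of a brick heavy for red, and each red point dominating the upper corner
of a brick heavy for blue. A marked point belongs to at least $\Gamma$ pairs. Its
partners are the points of the other color in a box. We list them by looking up
at most $\Gamma/w$ bricks in a trie of the nonempty bricks, in time $O(\Gamma)$
plus the number of partners. So all the pairs with a marked point are listed in
$O(Nw+k')$ time.

Now delete the marked points. Take as sentinels the corresponding corners of the
heavy bricks that retain a point of their color. Property (i) of
Lemma~\ref{lem:sent} holds as before. Property (ii) holds because the remaining
points are unmarked and the brick of each red sentinel retains a red point.
Sections~\ref{sec:sent}--\ref{sec:rec} use nothing else about the deletions, so
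by Lemma~\ref{lem:step}(i) the children report all the other pairs. We remove
duplicates by bucket sorting, with the points of the instance numbered from $1$
to $N$. Since each point lies in $O(1)$ children, the work outside the recursive
calls is $O(Nw+k')$.

It remains to bound the number of instances in which two given points form a
dominating pair. By Lemma~\ref{lem:window}, they do so in at most one rich child
of each shape, and in at most two poor children, one for each color. In every
child the product $V$ of the widths is smaller by a factor of at least $K$.
By (\ref{eq:K}),
\[ \left((1+\log K)^d+2\right)K^{-\eta}~\le~1/2. \]
By induction, an instance and its descendants include at most
$1+\frac12\cdot2V^\eta\le2V^\eta$ such instances. At the root
$V^\eta=O(\log^\eps n)$, so the terms $k'$ add up to $O(k\log^\eps n)$.
\qed
\end{proof}

Under the transformation of Section~\ref{sec:prev}, containment between boxes in
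$\mathbb{R}^m$ becomes dominance in $\mathbb{R}^{2m}$. The algorithms of
\cite{CLP11,ACT14} thus list the $k$ containments among $n$ boxes in
$O(n\log^{2m-3}n+k)$ time. Theorems~\ref{thm:max} and~\ref{thm:rep} lower the
first term for every $m\ge3$.

\begin{corollary}
Given $n$ axis-parallel boxes in $\mathbb{R}^m$, with $m\ge2$, we can find those
contained in no other box in $O(n\log^{m-1+\eps}n)$ time, and list all $k$
containments in $O(n\log^{m-1+\eps}n+k\log^\eps n)$ time.
\end{corollary}

\section{Conclusions}
\label{sec:concl}

We have given a simultaneous descent, resembling that of wavelet tree intersection, in a
product of tries, and used it to show that maxima and batched dominance cost one
logarithmic factor for every two dimensions. The saving comes from
Lemma~\ref{lem:count}: the levels at which a class can stop are nearly determined
by their depths on either side of a partition of the coordinates.

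The hidden constants grow very quickly with $d$ and $1/\eps$, and we make no
claim of practical efficiency. Nor do we prove that the new exponent is optimal,
as the known comparison lower bound is only $\Omega(n\log n)$ \cite{KLP75}. It
would be interesting to remove the $\eps$, and to reach the exponent
$\lfloor d/2\rfloor-1$ for odd $d$. Our method also does not count dominating
pairs faster than it lists them, because a point can be deleted cheaply only when
one witness suffices or when the output pays for the work.

\begin{thebibliography}{99}

\bibitem{AAL12}
P.~Afshani, L.~Arge, and K.~G. Larsen.
Higher-dimensional orthogonal range reporting and rectangle stabbing in the
pointer machine model. In {\em Proc. SoCG}, 2012.

\bibitem{ABC17}
P.~Afshani, J.~Barbay, and T.~M. Chan.
Instance-optimal geometric algorithms. {\em J. ACM}, 64(1), 2017.

\bibitem{ACT14}
P.~Afshani, T.~M. Chan, and K.~Tsakalidis.
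Deterministic rectangle enclosure and offline dominance reporting on the RAM.
In {\em Proc. ICALP}, 2014.

\bibitem{BK02}
J.~Barbay and C.~Kenyon.
Adaptive intersection and $t$-threshold problems. In {\em Proc. SODA}, 2002.

\bibitem{Ben80}
J.~L. Bentley.
Multidimensional divide-and-conquer. {\em Comm. ACM}, 23(4):214--229, 1980.

\bibitem{BM80}
J.~L. Bentley and H.~A. Maurer.
Efficient worst-case data structures for range searching.
{\em Acta Informatica}, 13:155--168, 1980.

\bibitem{BKS01}
S.~B\"orzs\"onyi, D.~Kossmann, and K.~Stocker.
The skyline operator. In {\em Proc. ICDE}, 2001.

\bibitem{CLP11}
T.~M. Chan, K.~G. Larsen, and M.~P\u{a}tra\c{s}cu.
Orthogonal range searching on the RAM, revisited.
In {\em Proc. SoCG}, 2011. arXiv:1103.5510.

\bibitem{CNRT18}
T.~M. Chan, Y.~Nekrich, S.~Rahul, and K.~Tsakalidis.
Orthogonal point location and rectangle stabbing queries in 3-d.
In {\em Proc. ICALP}, 2018. arXiv:1805.08602.

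\bibitem{CP10}
T.~M. Chan and M.~P\u{a}tra\c{s}cu.
Counting inversions, offline orthogonal range counting, and related problems.
In {\em Proc. SODA}, 2010.

\bibitem{ES35}
P.~Erd\H{o}s and G.~Szekeres.
A combinatorial problem in geometry. {\em Compositio Math.}, 2:463--470, 1935.

\bibitem{GBT84}
H.~N. Gabow, J.~L. Bentley, and R.~E. Tarjan.
Scaling and related techniques for geometry problems. In {\em Proc. STOC}, 1984.

\bibitem{GNP12}
T.~Gagie, G.~Navarro, and S.~J. Puglisi.
New algorithms on wavelet trees and applications to information retrieval.
{\em Theoretical Computer Science}, 426--427:25--41, 2012. Preprint on arXiv,
November 2010.

\bibitem{GGV03}
R.~Grossi, A.~Gupta, and J.~S. Vitter.
High-order entropy-compressed text indexes. In {\em Proc. SODA}, 2003.

\bibitem{HW87}
D.~Haussler and E.~Welzl.
$\eps$-nets and simplex range queries.
{\em Discrete \& Computational Geometry}, 2:127--151, 1987.

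\bibitem{KR84}
D.~G. Kirkpatrick and S.~Reisch.
Upper bounds for sorting integers on random access machines.
{\em Theoretical Computer Science}, 28:263--276, 1984.

\bibitem{KS85}
D.~G. Kirkpatrick and R.~Seidel.
Output-size sensitive algorithms for finding maximal vectors.
In {\em Proc. SoCG}, 1985.

\bibitem{KLP75}
H.~T. Kung, F.~Luccio, and F.~P. Preparata.
On finding the maxima of a set of vectors. {\em J. ACM}, 22(4):469--476, 1975.

\end{thebibliography}

\end{document}
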